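\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\iotabar}{\overline{\iota}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\title{\bf On Anomalies and Symmetric Dualities of Free Fermion Nets}
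\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a finite group $G$ act on two free fermion nets through real representations. We prove that the two actions have the same anomaly if and only if, after the same representation is added to both, they are related by a Kramers--Wannier type duality. The two nets then extend a common $G$-invariant lattice subnet, and each arises from the other by gauging a finite abelian group. By folding, free fermions with any anomaly-free finite symmetry have a simple rational symmetric boundary condition once vector-like free fermions are added. The proof identifies the associator of the twisted representations with the obstruction to a surgery on a $G$-lattice.
\end{abstract}

\section{Introduction}

A chiral conformal field theory can be described by a conformal net, which assigns a von Neumann algebra to each interval of the circle. When a finite group $G$ acts on the net, the twisted representations form M\"uger's braided $G$-crossed category~\cite{Mu}. For a holomorphic net there is one irreducible twisted sector for each element of $G$. The associator of these sectors is a class in $H^3(G,U(1))\cong H^4(G,\ZZ)$, called the anomaly of the action.

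Nojima~\cite{No} studied a finite index inclusion $\cB\subset\cA$ preserved by $G$. He showed how the twisted representations of $\cA$ are induced from those of $\cB$ by means of the equivariant Q-system of the inclusion. Two equivariant extensions of the same net therefore have related twisted representations. In particular, if two holomorphic extensions share no sector of $\cB$ except the vacuum, then their anomalies agree (see Proposition~\ref{prop:matching} for the case that we need). We ask for the converse: is an equality of anomalies always explained by a common subnet?

This question is well known in another form. A common subnet as above gives an irreducible $G$-invariant topological defect between the two chiral theories. Folding turns the defect into a simple symmetric conformal boundary condition for the theory which has one of them as left-movers and the other as right-movers. An anomaly obstructs such a boundary condition~\cite{HTHR,TW}, and it has often been asked whether there is any other obstruction; see~\cite{LHYO,CRSS}. For a fixed theory the boundary condition can fail to exist~\cite{Abs}. It is therefore natural to allow vector-like spectators, which carry the same representation on the left and on the right.

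For free fermions, symmetric boundary conditions are known for anomaly-free tori~\cite{BST}. Further families have recently been obtained from duality defects and from topological field theory~\cite{ABMV,WZ,OWWZ}. The related null vector criterion of Haldane~\cite{Ha} has been shown to follow from anomaly cancellation for $U(1)$ symmetries (see~\cite{WY}) and, after stacking with trivial edges, for $\ZZ/2$~\cite{HL}. We know of no such result for general finite groups. The difficulty is that the anomaly is then a torsion class, and no symmetry currents are available from which to build the boundary.

In this article we settle the stable question for free fermions and every finite group. Write $\cF(W)$ for the free fermion net on a real representation $W$.

\begin{theorem}\label{thm:main}
Let $W_1$ and $W_2$ be real representations of a finite group $G$. The following are equivalent.
\begin{enumerate}
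\item[(a)] The virtual representation $W_1-W_2$ has dimension zero, and its classes $w_1$, $w_2$ and $p_1/2$ vanish.
\item[(b)] There is a real representation $U$ such that $W_1\oplus U$ and $W_2\oplus U$ are $G$-dual in the sense of Definition~\ref{def:dual}. That is, $\cF(W_1\oplus U)$ and $\cF(W_2\oplus U)$ contain a common $G$-invariant lattice subnet of finite index, the two actions agree on it, and the two extensions share none of its sectors except the vacuum.
\end{enumerate}
\end{theorem}

Condition (a) is the usual anomaly cancellation for free fermions~\cite{JF}. The new implication is (a)$\Rightarrow$(b). The other one is anomaly matching, for which we include a proof. If interacting spectators were allowed, a symmetric boundary would be easy to find, since gauging $G$ on a half-space joins a non-anomalous theory to its orbifold. The content of the theorem is that free spectators suffice, and that only an abelian group has to be gauged, even when $G$ is simple. The theorem is a stable statement, and $U$ cannot be dropped from it (Remark~\ref{rem:stable}).

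The proof has three steps. First, an induction theorem of Deligne~\cite{De} allows us to bosonize both actions so that they differ only by a torus-valued cocycle. Second, the vanishing of twice the anomaly allows us to move this cocycle into an isotropic sublattice, after adding permutation representations. Third, we perform surgery on that sublattice, in the manner familiar from the theory of quadratic forms. The only remaining obstruction turns out to be the anomaly itself.

Section 2 collects the representation theory and the group cohomology that we use. Section 3 defines dualities and computes the anomaly from twisted representations. Section 4 contains the proof of Theorem~\ref{thm:main} and its consequences.

\section{Preliminaries}

Throughout, $G$ is a finite group and representations are real, orthogonal and finite dimensional. We identify $H^3(G,U(1))$ with $H^4(G,\ZZ)$ by sending a cocycle $e^{2\pi i c}$ to the class of $\delta c$.

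\subsection{Spin representations and frames}

A representation is \emph{spin} if it lifts to the spin group. Four copies of any representation are spin. For a spin representation $W$, let $\lambda(W)\in H^4(G,\ZZ)$ be the pull-back of $p_1/2$, the generator of $H^4(B\Spin(m),\ZZ)$ for $m\ge5$. This class is additive. It does not depend on the lift: a change of lift adds the pull-back of the class of a trivial bundle over $B(\ZZ/2)$ with its non-trivial spin structure, and that class is zero because its reduction modulo $2$ is $w_4=0$.

Condition (a) of Theorem~\ref{thm:main} thus says the following. We have $\dim W_1=\dim W_2$, and for one (equivalently, every) $U$ such that $W_1\oplus U$ is spin, $W_2\oplus U$ is also spin and $\lambda(W_1\oplus U)=\lambda(W_2\oplus U)$.

A \emph{frame} of $W$ is an orthogonal identification $W=\CC^n$ under which $G$ permutes the $n$ coordinate planes. The representation is then a homomorphism
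\[
G\to O(2)\wr S_n=(\RR^n/\ZZ^n)\rtimes\Sigma_n .
\]
Here $\Sigma_n$ is generated by the permutations and the complex conjugations of the coordinates, and it acts on $\ZZ^n$ by signed permutations. We call the resulting homomorphism $G\to\Sigma_n$ the \emph{linear part}. If $\rho$ is a two-dimensional representation of a subgroup $H$, then $\Ind_H^G\rho$ has a frame whose linear part depends only on $\det\rho$.

The next lemma goes back to Serre and Deligne; see~\cite{De}. We include a proof.

\begin{lemma}\label{lem:deligne}
Every virtual representation of dimension zero and trivial determinant lies in the group $J(G)$ generated by the elements $\Ind_H^G(\rho-1-\det\rho)$ with $H\le G$ and $\dim\rho=2$.
\end{lemma}

\begin{proof}
By Solomon's theorem~\cite{So}, $1=\sum_H a_H\Ind_H^G1$ with integers $a_H$ and hyperelementary subgroups $H$. Hence $x=\sum_H a_H\Ind_H^G\Res_Hx$ for every $x$. Hyperelementary groups are supersolvable, so we may assume that $G$ is supersolvable.

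We prove $W\equiv\dim W-1+\det W$ modulo $J(G)$ by induction on $\dim W$. The case of dimension one is trivial. If $W=W'\oplus W''$, we use the induction hypothesis and the generator given by $\rho=\det W'\oplus\det W''$. Suppose that $W$ is irreducible of dimension at least two. By the theorem of Borel and Serre~\cite{BS}, the image of $G$ normalizes a maximal torus of $O(W)$. By irreducibility $\dim W$ is even and $G$ permutes the planes of this torus transitively. So $W=\Ind_H^G\rho$ with $\dim\rho=2$, and $W\equiv\Ind_H^G1\oplus\Ind_H^G\det\rho$. The right side is reducible and has the same dimension and determinant as $W$, so the previous case applies.
\end{proof}

\begin{corollary}\label{cor:frames}
If $W_1$ and $W_2$ have the same dimension and determinant, then there is $U$ such that $W_1\oplus U$ and $W_2\oplus U$ have frames with the same linear part.
\end{corollary}

\begin{proof}
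The representations $\Ind\rho$ and $\Ind(1\oplus\det\rho)$ have frames with the same linear part. So Lemma~\ref{lem:deligne} gives $W_1-W_2=W_1'-W_2'$, where $W'_1$ and $W'_2$ are framed with the same linear part. Choose $m$ such that $Z=\CC[G]^{m}$ contains $W_1$, and put $U=W_1'\oplus(Z\ominus W_1)$. Then $W_i\oplus U\cong W_i'\oplus Z$ for $i=1,2$, and $Z$ is framed.
\end{proof}

\subsection{The relation module}

Let $F$ be the free $\ZZ G$-module with basis $[g]$, $g\in G$. Define $R$ by the exact sequence
\begin{equation}\label{eq:relation}
0\to R\to F\to\ZZ G\to\ZZ\to0,\qquad [g]\mapsto g-1 .
\end{equation}
The elements $\bu_{g,k}=[g]+g[k]-[gk]$ generate $R$ as a module and form a $2$-cocycle. A $1$-cochain with values in a $G$-module $A$ is the same as a $G$-map $F\to A$, and its coboundary is the image of $\bu$.

The sequence \eqref{eq:relation} splits over $\ZZ$, and its middle terms are free. Hence the cup product with $\bu$ is an isomorphism~\cite{EM}
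\begin{equation}\label{eq:shift}
H^i(G,\Hom(R,A))\xrightarrow{\ \cong\ }H^{i+2}(G,A),\qquad i\ge1 .
\end{equation}

\section{Free fermion nets and twisted representations}

\subsection{Lattice nets and dualities}

For a positive definite integral lattice $L$, let $\hat L$ be the central extension of $L$ by $U(1)$ with commutator $(-1)^{(x,y)+(x,x)(y,y)}$. It defines a unitary vertex operator superalgebra $V_L$ and a graded-local conformal net $\cA_L$; see~\cite{Ka,DX,CKLW,CGH}. An isomorphism of such extensions will always fix $U(1)$ and cover an isometry. It induces an isomorphism of the nets.

For $L=\ZZ^n$, the group $\hat L$ is generated by $U(1)$ and anticommuting elements $e_1,\dots,e_n$. The boson--fermion correspondence identifies $\cA_{\ZZ^n}$ with $\cF(\CC^n)$. Under it, $O(2)\wr S_n$ acts through $\hat L$. The group $\Sigma_n$ permutes and inverts the $e_j$, and $v\in\RR^n$ multiplies the elements over $x\in L$ by $e^{2\pi i(v,x)}$. So a frame of $W$ presents $\cF(W)$ as a lattice net with an action of $G$ on $\hat L$.

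\begin{definition}\label{def:dual}
A \emph{$G$-duality} between $W_1$ and $W_2$ consists of frames, with lattices $L_1$ and $L_2$, invariant sublattices $M_i\subset L_i$ of finite index, and an equivariant isomorphism $\hat M_1\to\hat M_2$. We use it to identify $M_1=M_2=M$ and the rational spans of $L_1$ and $L_2$, and we require $L_1\cap L_2=M$.
\end{definition}

Given a duality, $\cB=\cA_M$ is a common invariant subnet of $\cF(W_1)$ and $\cF(W_2)$. It is the fixed point net of $\cF(W_i)$ under the finite abelian group $K_i=M^*/L_i$. The decompositions $V_{L_i}=\bigoplus_{\mu\in L_i/M}V_{M+\mu}$ have only $V_M$ in common. Since $L_1+L_2=M^*$, the map $L_2/M\to K_1$ is bijective. So $V_{L_2}$ contains exactly one $\cB$-sector from each $K_1$-twisted sector of $V_{L_1}$; in other words, $\cF(W_2)$ is obtained by gauging $K_1$. Every framed representation is dual to itself, and direct sums of dualities are dualities.

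For two framed representations of the same dimension, let $\Gamma=L_1\oplus L_2$ with the indefinite form $(x_1,y_1)-(x_2,y_2)$. Let $\hat\Gamma$ be the quotient of $\hat L_1\times\hat L_2$ by the diagonal $U(1)$. This is a central extension of $\Gamma$ by $U(1)$, which we embed through the first factor. Over vectors of even norm its commutator is $(-1)^{(x,y)}$. In particular it is abelian over every isotropic sublattice. We call an invariant isotropic sublattice $N$ \emph{split} if it has an equivariant section $N\to\hat\Gamma$ which is a homomorphism.

\begin{lemma}\label{lem:lagrangian}
A split sublattice $N\subset\Gamma$ with $N=N^\perp$ gives a $G$-duality.
\end{lemma}

\begin{proof}
Since each $L_i$ is definite, $N$ is the graph of an equivariant isometry $\phi\colon M_1\to M_2$ between sublattices of finite index. Since $N$ is primitive, $M_1=L_1\cap\phi^{-1}(L_2)$. For $a\in\hat M_1$ there is a unique $b\in\hat M_2$ such that $(a,b)$ lies in the image of the section. The map $a\mapsto b$ is the required isomorphism.
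\end{proof}

\subsection{Twisted representations and the anomaly}\label{sec:anomaly}

Let $n\geq3$, and identify $\RR$ with $S^1\setminus\{-1\}$. Let $\cP$ be the group of smooth paths $\RR\to\Spin(2n)$ which equal $1$ near $-\infty$ and are constant near $+\infty$. Let $\cL\subset\cP$ consist of the paths that end at $1$. Loops are implemented on the fermionic Fock space by even unitaries, which are localized in the support of the loop and unique up to a phase~\cite{PS}. The implementers of elements of $\cL$ form the level one central extension $\tilde\cL$.

A path $\gamma\in\cP$ acts on $w\in\tilde\cL$ as follows. Choose a loop which agrees with $\gamma$ near the support of $w$, and conjugate $w$ by its implementer. By locality the result $\gamma\cdot w$ does not depend on the loop.

Let $h\colon G\to\Spin(2n)$ be a homomorphism. Choose $\gamma_g\in\cP$ ending at $h(g)$, and $w_{g,k}\in\tilde\cL$ over $\gamma_g\gamma_k\gamma_{gk}^{-1}$. Then
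\begin{equation}\label{eq:omega}
(\gamma_g\cdot w_{k,l})\,w_{g,kl}\,w_{gk,l}^{-1}\,w_{g,k}^{-1}\in U(1)
\end{equation}
is a $3$-cocycle, whose class $\omega(h)\in H^4(G,\ZZ)$ is independent of the choices.

This class is the associator of twisted representations. Let $D=D_n$ be the even sublattice of $\ZZ^n$. Suppose that $8$ divides $n$, and let $E$ be the union of $D$ and one of its two spinor cosets. Then $\cA_E$ is a holomorphic local net. The loop group acts on its vacuum space at level one, and constant loops act by automorphisms. The recipe above turns $\gamma_g$ into an automorphism $\rho_g$ of $\bigcup_{I\Subset\RR}\cA_E(I)$. It is trivial on the far left, equals $h(g)$ on the far right, and is transportable. So $\rho_g$ is a $g$-twisted representation in the sense of~\cite{Mu}. We have $\rho_g\rho_k=\Ad(w_{g,k})\rho_{gk}$ and $\rho_g(w)=\gamma_g\cdot w$. Hence $\omega(h)$ is the usual obstruction class of $g\mapsto\rho_g$ on any large enough local algebra.

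\subsection{The anomaly of a framed representation}

The maximal torus of $\Spin(2n)$ is $\RR^n/D$, and we write $\exp$ for the quotient map. Fix a smooth function $\chi$ on $\RR$ which is $0$ on $(-\infty,2]$ and $1$ on $[3,\infty)$. The following is a form of the Frenkel--Kac--Segal construction. The signs in it hold for one of the two orientations of $\RR$, which we fix.

\begin{lemma}\label{lem:fks}
There is a $\Sigma_n$-equivariant homomorphism $\tau\colon\hat D\to\tilde\cL$, fixing $U(1)$, such that for $a$ over $x\in D$ the unitary $\tau(a)$ implements $\exp(\chi x)$, and
\[
\exp(\chi v)\cdot\tau(a)=e^{\pi i(v,x)}\tau(a),\qquad v\in\RR^n .
\]
\end{lemma}

\begin{proof}
Let $\theta\in[0,1]$ be the angle on $S^1$, measured in turns from $-1$. Left multiplication by $a$ on $V_{\ZZ^n}$ implements the loop $\exp(\theta x)$. For a smooth real function $\varphi$ on $S^1$, let $\mathsf W(\varphi v)$ be the Weyl operator implementing $\exp(\varphi v)$. Conjugation by it multiplies $a$ by $e^{2\pi i(v,x)\int\varphi\,d\theta}$, and multiplies $\mathsf W(\psi x)$ by $e^{2\pi i(v,x)\int\varphi\,d\psi}$; see~\cite[Chapter 13]{PS}.

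Put $\psi=\chi-\theta$ and $\tau(a)=\mathsf W(\psi x/2)\,a\,\mathsf W(\psi x/2)$. The Weyl operators $\mathsf W(\psi x/2)$ commute with each other. In a product $\tau(a)\tau(b)$, the two phases from moving them past $a$ and $b$ cancel. So $\tau$ is a homomorphism, and it is visibly equivariant. Conjugation by $\mathsf W(\varphi v)$ multiplies $\tau(a)$ by $e^{2\pi i(v,x)\int\varphi\,d\chi}$. Taking $\varphi=\chi$ near $[2,3]$ gives the formula, since $\int\chi\,d\chi=1/2$.
\end{proof}

Let $\pi\colon G\to\Spin(2n)$ be a homomorphism which lifts a homomorphism to $\Sigma_n$. It acts on $\ZZ^n$, written $x\mapsto gx$, and on the central extension, written $a\mapsto\pi_g(a)$. Suppose that $h(g)=\exp(\xi_g)\pi(g)$ is also a homomorphism. Then
\[
u_{g,k}=\xi_g+g\xi_k-\xi_{gk}
\]
lies in $D$. Choose $a_{g,k}\in\hat D$ over $u_{g,k}$, and put
\begin{equation}\label{eq:Omega}
\Omega(g,k,l)=e^{\pi i(\xi_g,\,gu_{k,l})}\;\pi_g(a_{k,l})\,a_{g,kl}\,a_{gk,l}^{-1}\,a_{g,k}^{-1}.
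\end{equation}

\begin{lemma}\label{lem:formula}
We have $\omega(h)=\omega(\pi)+[\Omega]$. Moreover $2[\Omega]=[(u\cup u)]$, where the cup product is taken with the bilinear form.
\end{lemma}

\begin{proof}
Choose paths $\gamma^0_g$ for $\pi$ which are constant on $[1,\infty)$, and lifts $w^0_{g,k}$. Put $\gamma_g=\exp(\chi\xi_g)\gamma_g^0$. Then $\gamma_g\gamma_k\gamma_{gk}^{-1}$ is the product of $\gamma^0_g\gamma^0_k(\gamma^0_{gk})^{-1}$ and $\exp(\chi u_{g,k})$, which have disjoint supports. So we may take $w_{g,k}=w^0_{g,k}\tau(a_{g,k})$, and all the $w^0$ commute with all the $\tau(a)$.

The path $\gamma_g$ acts on $w^0_{k,l}$ as $\gamma_g^0$ does. By Lemma~\ref{lem:fks} it sends $\tau(a_{k,l})$ to $e^{\pi i(\xi_g,gu_{k,l})}\tau(\pi_g(a_{k,l}))$. Substituting in \eqref{eq:omega} gives the first claim.

For the second, choose the $a_{g,k}$ in the subgroup generated by $-1$ and the $e_j$. This subgroup is invariant under $\Sigma_n$ and meets $U(1)$ in $\{\pm1\}$. Hence $\Omega^2=e^{2\pi i(\xi\cup u)}$, and $\delta(\xi\cup u)=(u\cup u)$.
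\end{proof}

The next statement is known. It expresses that $\tilde\cL\to\cP$ is a model of the string group~\cite{BCSS}; for conformal nets see~\cite{BK1,BK2}.

\begin{proposition}\label{prop:lambda}
If $h$ lifts the representation $W$, then $\omega(h)=\lambda(W)$.
\end{proposition}

\begin{proof}
Make the choices in \eqref{eq:omega} for the whole group $\Spin(2n)$, as Borel functions and with supports in a fixed interval. This gives a Borel $3$-cocycle. By Wigner's theorem~\cite{Wi}, Borel cohomology with coefficients in $U(1)$ in degree three is naturally isomorphic to $H^4(B\Spin(2n),\ZZ)$. So there is an integer $m$ with $\omega(h)=m\lambda(W)$ for all $G$ and $h$.

Take $G=\ZZ/p$ for an odd prime $p$, take $\pi$ trivial, and send a generator to $\exp(x/p)$ for a root $x$. The coordinates of $u$ are, up to sign, the Euler classes of the planes. So $2\omega(h)=[(u\cup u)]=p_1(W)=2\lambda(W)$, and this class is non-zero. Thus $m\equiv1$ modulo every odd prime, and $m=1$.
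\end{proof}

\section{Dualities from anomaly cancellation}

\subsection{Assumptions and notations}\label{sec:setup}

Until the end of Section~\ref{sec:surgery} we assume condition (a) of Theorem~\ref{thm:main}. We may add the same representation to $W_1$ and $W_2$ whenever we wish.

By Corollary~\ref{cor:frames}, we may assume that both are framed with the same linear part. Now add three copies of the framed representation $W_1$ to both, and some trivial planes. The linear part, as a representation on $\CC^n$, is then spin, and $n\ge 3$. Also $W_1$ is spin, and so $W_2$ is spin by (a). Choose lifts $\pi$, $h_1$, $h_2$ of these three representations. Then $h_i(g)=\exp(\xi^i_g)\pi(g)$ with $\xi_g^i\in\RR^n$.

We have $\Gamma=\ZZ^n\oplus\ZZ^n$ with its indefinite form, and we put $\xi=(\xi^1,\xi^2)$. The cocycle $u=\delta\xi$ takes values in the even lattice $D\oplus D$. Let
\[
f\colon R\to D\oplus D\subset\Gamma,\qquad f(\bu_{g,k})=u_{g,k},
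\]
be the restriction to $R$ of the $G$-map $[g]\mapsto\xi_g$.

There are two actions of $G$ on $\hat\Gamma$. The \emph{linear action} is $\pi_g$ on both factors. The \emph{actual action} is $\pi_g$ followed by multiplication by $e^{2\pi i(\xi_g,x)}$ over $x\in\Gamma$. The diagonal $\Delta\subset\Gamma$ satisfies $\Delta=\Delta^\perp$, and the section $(a,a)$ splits it for the linear action. Our aim is to find a sublattice $N=N^\perp$ which is split for the actual action.

Define $\Omega$ by \eqref{eq:Omega}, now with $\xi$, $u$ and the $a_{g,k}$ taken in $\Gamma\otimes\RR$, $\Gamma$ and $\hat\Gamma$. It is the quotient of the cocycles for $h_1$ and $h_2$. By Lemma~\ref{lem:formula} and Proposition~\ref{prop:lambda},
\begin{equation}\label{eq:vanishing}
[\Omega]=\lambda(W_1)-\lambda(W_2)=0,\qquad [(u\cup u)]=2[\Omega]=0 .
\end{equation}

\subsection{Extension of invariant quadratic forms}

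The function $q(x)=\frac12(f(x),f(x))$ is an invariant integer-valued quadratic form on $R$. We first show that the second equation of \eqref{eq:vanishing} extends it to the free module $F$. The point is that no extra obstruction appears at the prime $2$.

\begin{proposition}\label{prop:extension}
Let $q$ be an invariant integer-valued quadratic form on $R$, and put $b(x,y)=q(x+y)-q(x)-q(y)$. If $[b(\bu\cup\bu)]=0$ in $H^4(G,\ZZ)$, then $q$ extends to an invariant integer-valued quadratic form on $F$.
\end{proposition}

\begin{proof}
Put $P=F^*$, $C=R^*$ and $P_0=(\ZZ G)^*$. Dualizing \eqref{eq:relation} gives exact sequences
\[
0\to A\to P\to C\to0,\qquad 0\to\ZZ\varepsilon\to P_0\to A\to0,
\]
where $\varepsilon$ is the augmentation.

We first extend $b$ as a bilinear form. View it as a $G$-map $R\to C$. By \eqref{eq:shift} and the hypothesis, the cocycle $b(\bu)$ with values in $C$ is a coboundary. So $b$ extends to a $G$-map $F\to C$. Since $F$ is free, this map lifts to $F\to P$. Thus $b$ is the image of an invariant element of $P\otimes P$.

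The symmetric square $S^2P$ is the group of integer-valued quadratic forms on $F$. Consider the sequences
\[
\begin{array}{ccccccccccc}
0&\to&\Lambda^2A&\to&A\otimes P&\to&S^2P&\to&S^2C&\to&0,\\[2pt]
0&\to&A\otimes A&\to&(A\otimes P)\oplus(P\otimes A)&\to&P\otimes P&\to&C\otimes C&\to&0 .
\end{array}
\]
Their first maps are $a\wedge a'\mapsto a\otimes a'-a'\otimes a$ and $t\mapsto(t,-t)$. Both are exact, as one sees from a splitting $P=A\oplus C$ over $\ZZ$. The first sequence maps to the second: by antisymmetrization on $\Lambda^2A$, by $a\otimes p\mapsto(a\otimes p,p\otimes a)$ on the next term, and by polarization on the last two terms.

Two connecting maps take $q$ to a class $o(q)\in H^2(G,\Lambda^2A)$. Since $A\otimes P$ is a free $\ZZ G$-module, $o(q)=0$ exactly when $q$ lifts to an invariant element of $S^2P$. The image of $o(q)$ in $H^2(G,A\otimes A)$ is the corresponding class of $b$, which is zero by the first step. It remains to show that
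\begin{equation}\label{eq:injective}
H^2(G,\Lambda^2A)\to H^2(G,A\otimes A)
\end{equation}
is injective.

For this we use the exact sequences
\[
0\to A\xrightarrow{\varepsilon\wedge\,\cdot}\Lambda^2P_0\to\Lambda^2A\to0,\qquad
0\to A\xrightarrow{\varepsilon\otimes\,\cdot}P_0\otimes A\to A\otimes A\to0 .
\]
Write $\bar p$ for the image in $A$ of $p\in P_0$. The map $p\wedge p'\mapsto p\otimes\bar p'-p'\otimes\bar p$ sends the first sequence to the second. It is the identity on $A$ and antisymmetrization on $\Lambda^2A$. So the connecting map $H^2(G,\Lambda^2A)\to H^3(G,A)$ factors through \eqref{eq:injective}.

Finally, $P_0\cong\ZZ G$, and the stabilizer of an unordered pair of distinct elements of $G$ is trivial or swaps them. So $\Lambda^2P_0$ is a sum of free modules and of modules induced from the sign module $\ZZ^-$ of subgroups of order two. Since $H^2(\ZZ/2,\ZZ^-)=0$, we get $H^2(G,\Lambda^2P_0)=0$. The connecting map is therefore injective, and so is \eqref{eq:injective}.
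\end{proof}

\subsection{Adding permutation representations}

For a finite $G$-set $Y$, let $D_Y$ be the even sublattice of $\ZZ^Y$. The permutation representation $\CC[Y]$ has an obvious frame, with lattice $\ZZ^Y$.

\begin{lemma}\label{lem:spectators}
Let $q$ be an invariant integer-valued quadratic form on $F$. There are a finite $G$-set $Y$, with $\CC[Y]$ spin, and $G$-maps $j_1,j_2\colon F\to D_Y$ such that
\[
|j_1(x)|^2-|j_2(x)|^2=-2q(x),
\]
and $j_1-j_2\colon F\to\ZZ^Y$ is injective with primitive image.
\end{lemma}

\begin{proof}
The module $F$ has a $\ZZ$-basis which is permuted by $G$. Let $x_s$ be the coordinates. The form $q$ is an integer combination of orbit sums of monomials $x_sx_t$. For an orbit $O$ of unordered pairs of distinct indices,
\[
2\sum_{\{s,t\}\in O}x_sx_t=\sum_{\{s,t\}\in O}(x_s+x_t)^2-\sum_{(s,t):\,\{s,t\}\in O}x_s^2 .
\]
Hence $-2q=\sum_{y\in Y_1}\ell_y^2-\sum_{y\in Y_2}\ell_y^2$ for two equivariant families of integral linear forms, indexed by $G$-sets $Y_1$ and $Y_2$. Add a copy of the family $(x_s)$ to each of them. Put $Y=Y_1\sqcup Y_2$, and let $j_i$ have coordinates $\ell_y$ on $Y_i$ and $0$ elsewhere. The displayed identity of the lemma holds. The map $j_1-j_2$ has the identity of $F$ as a block, so it is injective with primitive image.

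The coordinate sums of $j_1$ and $j_2$ are invariant linear forms. They agree modulo $2$, because $|j_1|^2-|j_2|^2$ is even. Add a fixed point to $Y$, and let both maps have the coordinate sum of $j_1$ as their new coordinate. Both now take values in $D_Y$. Finally add a second copy of $Y$, on which both maps vanish. Then $\CC[Y]$ is four copies of a real representation, so it is spin.
\end{proof}

\begin{proposition}\label{prop:isotropic}
After adding a representation $\CC[Y]$ to both sides and conjugating $h_1$ and $h_2$ by elements of the torus, we can choose $\xi$ so that the following hold, with $Q=f(R)$.
\begin{enumerate}
\item[(i)] $Q$ is isotropic.
\item[(ii)] The map $R\to\Gamma/\Delta$ induced by $f$ is injective with primitive image.
\item[(iii)] $\xi_g\in Q\otimes\RR$ for all $g$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:vanishing} and Proposition~\ref{prop:extension}, the form $q=\frac12(f,f)$ extends to $F$. Apply Lemma~\ref{lem:spectators} to the extension. Add $\CC[Y]$ to $W_1$, to $W_2$ and to the linear part, with the same lift each time. Since $\exp$ is trivial on $D_Y$, the new $h_i$ is represented by $(\xi_g^i,j_i([g]))$. With this choice the new $f$ is $(f,j_1,j_2)$ restricted to $R$. Its norm is $2q-2q=0$, which proves (i).

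The quotient map $\Gamma\to\Gamma/\Delta$ is $(x_1,x_2)\mapsto x_1-x_2$. The $Y$-component of the map in (ii) is thus the restriction of $j_1-j_2$ to the primitive submodule $R\subset F$. This proves (ii).

Real cohomology of $G$ vanishes in positive degrees. So $u=\delta\xi'$ for a cochain $\xi'$ with values in $Q\otimes\RR$, and $\xi'_g-\xi_g=v-gv$ for some $v\in\Gamma\otimes\RR$. Conjugation by $\exp(v)$ replaces $\xi$ by $\xi'$. It leaves $\pi$, $u$ and $f$ unchanged, and gives (iii).
\end{proof}

\subsection{Construction of the duality}\label{sec:surgery}

We keep the choices of Proposition~\ref{prop:isotropic}. They are again of the form described in Section~\ref{sec:setup}, so \eqref{eq:vanishing} still holds. We now use its first equation.

\begin{lemma}\label{lem:split}
The sublattice $Q$ is split for the linear action.
\end{lemma}

\begin{proof}
The extension $\hat\Gamma$ is abelian over $Q$, and $Q$ is a free abelian group. So there is a section $e\colon Q\to\hat\Gamma$ which is a homomorphism. Write
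\[
\pi_g(e(x))=\nu_g(gx)\,e(gx).
\]
Then $\nu$ is a $1$-cocycle with values in $\Hom(Q,U(1))$. If it is a coboundary, multiplying $e$ by a character makes $e$ equivariant.

Take $a_{g,k}=e(u_{g,k})$ in \eqref{eq:Omega}. The exponential factor is $1$, by (i) and (iii) of Proposition~\ref{prop:isotropic}. Since $e$ is a homomorphism and $u$ is a cocycle, we get
\[
\Omega(g,k,l)=\nu_g(gu_{k,l}).
\]
By (ii), $f$ identifies $R$ with $Q$ and $\bu$ with $u$. So $[\Omega]$ is the image of $[\nu]$ under the isomorphism \eqref{eq:shift}. As $[\Omega]=0$, we conclude that $[\nu]=0$.
\end{proof}

\begin{proof}[Proof of (a)$\Rightarrow$(b) in Theorem~\ref{thm:main}]
Put
\[
N=Q\oplus(\Delta\cap Q^\perp).
\]
The sum is direct by (ii) of Proposition~\ref{prop:isotropic}. It is invariant and isotropic.

We check that $N^\perp=N$. The form identifies $\Gamma/\Delta$ with $\Delta^*$. The image $\bar Q$ of $Q$ in $\Delta^*$ is primitive, and its annihilator is $\Delta\cap Q^\perp$. If $x\in N^\perp$, its image in $\Delta^*$ vanishes on this annihilator, and so lies in $\bar Q$. Thus $x=y+d$ with $y\in Q$ and $d\in\Delta$. Both $x$ and $y$ are orthogonal to $Q$, so $d$ is too. Hence $x\in N$.

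Both summands of $N$ are split for the linear action, the first by Lemma~\ref{lem:split} and the second as a sublattice of $\Delta$. The two sections commute, since $N$ is isotropic. So their product splits $N$ for the linear action. Finally $\xi_g\in Q\otimes\RR$ is orthogonal to $N$. The actual action and the linear action therefore coincide over $N$. Lemma~\ref{lem:lagrangian} now gives the duality.
\end{proof}

\subsection{Anomaly matching}

For the converse we pass to local nets, where the restriction of twisted representations from~\cite{No} is available. A related comparison of the anomalies of a theory and its abelian orbifold is made in~\cite{JF}.

\begin{lemma}\label{lem:bosonize}
Let $W_1$ and $W_2$ be $G$-dual, of dimension $2n>0$ with $8\mid n$, and suppose that $W_1$ is spin. Then $W_2$ is spin. Moreover there are lifts $h_i$ and even unimodular lattices $E_i$, as in Section~\ref{sec:anomaly}, such that the preimages of $M'=E_1\cap E_2$ in $\hat E_1$ and $\hat E_2$ are equivariantly isomorphic over the identity of $M'$.
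\end{lemma}

\begin{proof}
Let $D_i$ be the even sublattice of $L_i$, and put $M_0=D_1\cap D_2\subset M$. An element of $O(2)\wr S_n$ preserves the two spinor cosets if its determinant is $1$, and swaps them otherwise. Choose either spinor coset of $D_1$ to form $E_1$, which is then invariant.

Let $r=[E_1\cap D_2^*:E_1\cap D_2]$. Taking dual lattices gives $r=[E_1+D_2^*:E_1+D_2]=4/r$, so $r=2$. Thus $E_1$ meets exactly one non-zero coset of $D_2$ in $D_2^*$. This coset contains vectors of even norm, so it is a spinor coset. We use it to form $E_2$. It is invariant, so $W_2$ is oriented.

Extend the given isomorphism over $M_0$ to an isomorphism over $M'$, disregarding $G$. This is possible because the commutators agree and $U(1)$ is divisible. Fix a lift $h_1$. Let $\tilde G\to G$ be the double cover pulled back from $\Spin(W_2)$, with kernel $\{1,z\}$. It acts on $\hat M'$ through $\hat E_1$ and through $\hat E_2$, and these actions agree over $M_0$. The group $M'/M_0$ embeds in $E_1/D_1\times E_2/D_2$, so $G$ acts trivially on it. The two actions therefore differ by a homomorphism
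\[
\eta\colon\tilde G\to\Hom(M'/M_0,U(1)).
\]

Let $\chi_i$ be the restriction of the non-trivial character of $E_i/D_i$. The target of $\eta$ is generated by $\chi_1$ and $\chi_2$, and $\eta(z)=\chi_2\neq1$. So we can write $\eta=\chi_1^{\eta_1}\chi_2^{\eta_2}$ with homomorphisms $\eta_1,\eta_2\colon\tilde G\to\ZZ/2$ satisfying $\eta_1(z)=0$ and $\eta_2(z)=1$. The kernel of $\eta_2$ gives a lift $h_2$. After changing $h_1$ by the character $\eta_1$, the two actions agree.
\end{proof}

\begin{proposition}\label{prop:matching}
In the situation of Lemma~\ref{lem:bosonize}, let $\iota_i$ be the inclusion of $\cB=\cA_{M'}$ into $\cA_{E_i}$. Then $\beta=\iota_2\iotabar_1$ is irreducible, and $\omega(h_1)=\omega(h_2)$.
\end{proposition}

\begin{proof}
Fix an interval in which the twisted representations $\rho^i_g$ of Section~\ref{sec:anomaly} are localized. We work with the algebras of this interval and the conjugates $\iotabar_i$ of~\cite{LR}.

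The sectors of $\cB$ are the automorphisms $\mu\in(M')^*/M'$~\cite{DX}, and $\iotabar_i\iota_i=\bigoplus_{\mu\in E_i/M'}\mu$. By Frobenius reciprocity, $\dim\Hom(\beta,\beta)=\dim\Hom(\iotabar_1\iota_1,\iotabar_2\iota_2)=1$. Similarly $\iota_2\mu\cong\iota_2$ for $\mu\in E_2/M'$, and $\mu\iotabar_1\cong\iotabar_1$ for $\mu\in E_1/M'$. Since $E_1+E_2=(M')^*$, it follows that $\iota_2\mu\iotabar_1\cong\beta$ for every sector $\mu$.

Put $\sigma_1=\iotabar_1\rho^1_g\iota_1$ and $\sigma_2=\iotabar_2(\rho_g^2)^{-1}\iota_2$. By~\cite[Section 4.6]{No}, these are transportable endomorphisms of $\cB$, twisted by $g$ and by $g^{-1}$ respectively. The two actions of $G$ agree on $\cB$, so $\sigma_2\sigma_1$ is untwisted, and is a finite sum of sectors $\mu$. Since $\mathrm{id}\prec\iota_i\iotabar_i$, we have
\[
(\rho_g^2)^{-1}\beta\rho_g^1\prec\iota_2\,\sigma_2\sigma_1\,\iotabar_1 .
\]
The left side is irreducible and the right side is a multiple of $\beta$. Hence $\beta\rho_g^1\cong\rho_g^2\beta$.

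Perturbing $\rho_g^2$ by inner automorphisms does not change its obstruction class, so we may assume that $\beta\rho_g^1=\rho_g^2\beta$. Let $w^i_{g,k}$ be unitaries with $\rho^i_g\rho^i_k=\Ad(w^i_{g,k})\rho^i_{gk}$. Then $\beta(w^1_{g,k})^*w^2_{g,k}$ commutes with the image of $\beta$, so it is a scalar. We may therefore take $w^2_{g,k}=\beta(w^1_{g,k})$, and the two cocycles coincide.
\end{proof}

\begin{proof}[Proof of (b)$\Rightarrow$(a) in Theorem~\ref{thm:main}]
Dual representations have the same dimension. Add to the given duality the identity duality of three copies of $W_1\oplus U$ and of some trivial planes. We may then assume that $W_1\oplus U$ is spin, of positive dimension divisible by $16$. By Lemma~\ref{lem:bosonize}, $W_2\oplus U$ is spin. By Propositions~\ref{prop:matching} and~\ref{prop:lambda}, the two classes $\lambda$ agree.
\end{proof}

\subsection{Consequences}

Theorem~\ref{thm:main}, Lemma~\ref{lem:bosonize} and Proposition~\ref{prop:matching} together answer the question of the introduction for the holomorphic nets attached to spin representations.

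\begin{corollary}
Let $W_1$ and $W_2$ be spin representations of the same dimension, divisible by $16$. The twisted representations of their holomorphic nets have the same associator class if and only if the following holds. There is a spin representation $U$ such that, for suitable lifts and spinor cosets, the holomorphic nets of $W_1\oplus U$ and $W_2\oplus U$ are the extensions $\cA_{E_1}$ and $\cA_{E_2}$ of the net $\cA_{E_1\cap E_2}$, on which the two actions agree. In that case $\iota_2\iotabar_1$ is an irreducible defect of finite index between them, and its sector is $G$-invariant.
\end{corollary}

\begin{remark}
The lattice $N$ and its section are the data of a boundary state of the kind considered in~\cite{BST}, for left-movers $W_1\oplus U$ and right-movers $W_2\oplus U$. It is the sum over $x\in N$ of the Ishibashi states of the $n$ currents, with phases given by the section. It is rational, and it is simple because $L_1\cap L_2=M$. It is $G$-invariant because the section is equivariant.

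The same data satisfy Haldane's null vector criterion. Let $e$ be the section, and let $S$ be a finite invariant generating set of $N$. The potential $-\sum_{x\in S}(e(x)+e(x)^*)$ is $G$-invariant, and it has a unique minimum as a function on the characters of $N$. We make no claim here about the spectrum of the resulting Hamiltonian.
\end{remark}

\begin{remark}\label{rem:stable}
In general $U$ can be neither omitted nor taken to be trivial. Let $G$ be a non-trivial perfect group, let $W_1$ consist of $4|G|$ copies of a non-trivial representation, and let $W_2$ be trivial of the same dimension. Condition (a) holds, because $|G|$ annihilates $H^4(G,\ZZ)$. Suppose that there were a duality with $U$ trivial. Then $G$ would act trivially on $L_2$, and hence on $L_1$. So $G$ would act on $W_1$ through a torus, which is impossible.

On the other hand, every $U$ is a summand of $\RR[G]^m$ for large $m$. Tensoring with the identity defect of the complement shows that, under (a), the nets $\cF(W_1\oplus\RR[G]^m)$ and $\cF(W_2\oplus\RR[G]^m)$ have a common invariant subnet of finite index, over which they share only the vacuum, for all large $m$.
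\end{remark}

\end{document}
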